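\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{mathptmx}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Nonsmooth higher rank lattice actions]{Rigidity for Lipschitz and continuous actions of higher rank lattices below the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group $G$ of real rank $r\geq 2$. We consider actions of $\Gamma$ in dimension less than $r$, with no differentiability assumed, and prove that: (1) every Lipschitz action on a compact manifold preserves a probability measure; (2) no continuous action on a compact absolute neighborhood retract has a flag manifold of $G$ as a factor; (3) if $\Gamma$ has finite index in $SL_{r+1}(\mathbb Z)$, then every continuous action on a compact manifold induces a finite action on the first homology. The bound in (1) and (2) is optimal for $SL_{r+1}(\mathbb R)$. In place of Lyapunov exponents we use a counting principle of Borsuk-Ulam type.
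\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $G$ is a connected simple Lie group with finite center and real rank $r\geq 2$, and a lattice $\Gamma$ in $G$ is called a {\it higher rank lattice} of {\it rank} $r$. Actions are by homeomorphisms. Zimmer's conjecture predicts that $\Gamma$ has only finite actions on compact manifolds of small dimension; for lattices in $SL_{r+1}(\R)$, small means less than $r$. On the circle this was settled in two stages. First, Ghys and Burger-Monod showed that every action preserves a probability measure, and so has a finite orbit (\cite{Gh, BM}). Then Deroin-Hurtado showed that every action is finite (\cite{DH}), which Witte-Morris had proved for the finite index subgroups of $SL_n(\Z)$, $n\geq 3$ (\cite{Wi}). On dendrites, the first stage is due to Duchesne-Monod (\cite{DM}), and the structure of the actions was then described by Shi-Xu (\cite{SX1, SX2}). All these arguments use the order or the cut points of the underlying curve.

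\medskip

In higher dimensions, the first stage is due to Brown-Rodriguez Hertz-Wang for actions of class $C^{1+\epsilon}$ (\cite{BRW}), and their work is a main input to the finiteness theorem of Brown-Fisher-Hurtado (\cite{BFH}). Brown-Damjanovi\'c-Zhang reached the class $C^1$ in dimensions less than $r$ (\cite{BDZ}); see also \cite{LM} for the recent solution of the smooth volume-preserving case. These proofs are built on the derivative cocycle. The results of \cite{BV, Ye} on continuous actions of $SL_n(\Z)$ use finite subgroups instead, and do not pass to torsion-free subgroups of finite index.

\medskip

Our first theorem carries out the first stage in all dimensions without a derivative. We call an action on a metric space {\it Lipschitz} if each group element acts by a Lipschitz map. No bound on the Lipschitz constants is imposed.

\begin{thm}\label{main1}
Let $\Gamma$ be a higher rank lattice of rank $r$ and $M$ be a compact manifold with $\dim M<r$. Then every Lipschitz action of $\Gamma$ on $M$ preserves a Borel probability measure. Moreover, every nonempty closed invariant subset of $M$ carries such a measure.
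\end{thm}

On the circle, every action of a finitely generated group is conjugate to a Lipschitz one (\cite{DKN}). So Theorem \ref{main1} extends the invariant measure theorem of Ghys and Burger-Monod and, for lattices in $SL_{r+1}(\R)$, that of Brown-Rodriguez Hertz-Wang. The projective action on $\R P^r$ shows that the bound on the dimension is optimal for these lattices. We will in fact prove that all stationary measures for a suitable random walk are invariant, on a class of metric spaces that contains dendrites as well as manifolds (Theorem \ref{stiff}).

\medskip

The other two theorems need no regularity at all. Dendrites are the one-dimensional compact absolute retracts, so compact absolute neighborhood retracts (ANRs) generalize both dendrites and compact manifolds. An equivariant map can raise dimension: Cannon-Thurston mapped a circle equivariantly onto the boundary of hyperbolic $3$-space (\cite{CT}). The rank limits this phenomenon.

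\begin{thm}\label{main2}
Let $\Gamma<G$ be a higher rank lattice of rank $r$ acting on a nonempty compact metrizable ANR $X$. If there is a continuous equivariant map from $X$ to $G/Q$ for some proper parabolic subgroup $Q$, then $\dim X\geq r$.
\end{thm}

For the finite index subgroups of $SL_n(\Z)$, we confirm the prediction of the conjecture on the first homology, for all continuous actions and in the whole conjectured range. For $3$-manifolds, this problem was studied by Farb-Shalen (\cite{FS}).

\begin{thm}\label{main3}
Let $\Gamma$ be a finite index subgroup of $SL_n(\Z)$ with $n\geq 3$, acting on a compact topological manifold $M$ with $\dim M<n-1$. Then the induced action on $H_1(M;\Z)$ factors through a finite group.
\end{thm}

The proof of Theorem \ref{main1} starts from the theorem of Nevo-Zimmer, by which a non-invariant stationary measure has a measurable factor $G/Q$. This factor has $r$ coordinates that can be magnified independently. We use them to place in $M$ a large part of a grid $\{1,\cdots,m\}^r$, with nearly $m^r$ points. The main new ingredient, Proposition \ref{count}, shows that a manifold of dimension less than $r$ cannot hold many more than $m^{r-1}$ of them. Theorem \ref{main3} follows from the same proposition, together with Franks' semiconjugacy argument (\cite{Fr}) and a theorem of Berend. Obstructions of Borsuk-Ulam type were applied to proper actions of lattices by Bestvina-Feighn (\cite{BF}). The idea of working with chain maps in place of continuous maps, and of building them from bounds on Betti numbers as we do for Theorem \ref{main2}, comes from topological Helly theory (\cite{GPPTW}).

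\medskip

We do not prove the second stage, that is, the finiteness of the actions. Section \ref{examples} states what remains open and shows the role of the hypotheses.

\section{Preliminaries}

Here we collect the facts on metric spaces, stationary measures, and roots that will be needed, and prove a form of the Borsuk-Ulam theorem for chain maps. Chains and cohomology have coefficients in $\F$ unless stated otherwise.

\subsection{Metric spaces} We write $B(x,\rho)$ for an open ball. A compact metric space $X$ is {\it moderate} if there are constants $s, C\geq 1$ such that, for all sufficiently small $\rho>0$,
\begin{itemize}
\item[(M1)] $X$ is covered by at most $\rho^{-s}$ balls of radius $\rho$;
\item[(M2)] every ball $B(x,\rho)$ is contractible in $B(x,C\rho)$.
\end{itemize}
Manifolds may have boundary. When we speak of Lipschitz maps, a compact manifold is given a metric that is locally bi-Lipschitz to the Euclidean one, for instance a Riemannian distance. It is then moderate.

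\subsection{Stationary measures} Let $P$ be a minimal parabolic subgroup of $G$ and fix a maximal compact subgroup. For a parabolic subgroup $Q\supset P$, let $m_Q$ be the probability measure on $G/Q$ invariant under this compact subgroup. There is a fully supported probability measure $\mu$ on $\Gamma$ whose Poisson boundary is $(G/P,m_P)$; such a $\mu$ is called a {\it Furstenberg measure} (see \cite{BH}).

A probability measure $\nu$ on a compact metrizable $\Gamma$-space $X$ is {\it $\mu$-stationary} if $\nu=\sum_\gamma\mu(\gamma)\gamma_*\nu$. These measures form a compact convex set, which is nonempty when $X$ is, and its extreme points are ergodic. For each of them there is an essentially unique measurable $\Gamma$-equivariant map $gP\mapsto\nu_{gP}$ from $G/P$ to the probability measures on $X$ whose average is $\nu$.

The next theorem is due to Nevo-Zimmer (\cite{NZ}); the version for lattices is the commutative case of \cite[Theorem B]{BH}.

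\begin{thm}\label{NZ}
Let $\mu$ be a Furstenberg measure and $\nu$ be an ergodic $\mu$-stationary measure on $X$. If $\nu$ is not $\Gamma$-invariant, then there are a proper parabolic subgroup $Q\supset P$ and a measurable equivariant map $\pi:X\rightarrow G/Q$ with $\pi_*\nu=m_Q$.
\end{thm}

Applying the uniqueness above to $m_Q$, we get
\begin{equation}\label{dirac}
\pi_*\nu_{gP}=\delta_{gQ}\quad\text{for almost every } g\in G.
\end{equation}

We also need the theorem of Lubotzky-Mozes-Raghunathan (\cite{LMR}).

\begin{thm}\label{LMR}
A higher rank lattice $\Gamma<G$ is finitely generated, and its word length satisfies $|\gamma|\leq c\,d_G(e,\gamma)+c$ for some constant $c$, where $d_G$ is a left-invariant Riemannian distance on $G$.
\end{thm}

\subsection{Roots}\label{roots} Let $\mathfrak a$ be a Cartan subspace with $\exp\mathfrak a\subset P$, and order the restricted roots so that the positive root spaces are tangent to $P$. A maximal proper parabolic subgroup $Q\supset P$ corresponds to a simple root $\alpha$. Let $\mathfrak n$ be the sum of the root spaces $\mathfrak g_{-\beta}$, over the positive roots $\beta$ in which $\alpha$ occurs. Then $\exp\mathfrak n$ is a group, and $Z\mapsto\exp(Z)Q$ is a homeomorphism from $\mathfrak n$ onto an open subset of $G/Q$.

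\begin{lem}\label{u}
The simple roots can be numbered $\alpha_1,\cdots,\alpha_r$ in such a way that there are positive roots $\beta_1,\cdots,\beta_r$ and a closed embedding of groups $u:\R^r\rightarrow\exp\mathfrak n$ satisfying
\begin{itemize}
\item[(1)] the simple roots occurring in $\beta_i$ are exactly $\alpha_1,\cdots,\alpha_i$;
\item[(2)] $\exp(H)u(t)\exp(-H)=u(e^{-\beta_1(H)}t_1,\cdots,e^{-\beta_r(H)}t_r)$ for all $H\in\mathfrak a$, $t\in\R^r$.
\end{itemize}
In particular, the $\beta_i$ form a basis of $\mathfrak a^*$, and $t\mapsto u(t)Q$ is injective.
\end{lem}
\begin{proof}
The Dynkin diagram is connected, so we can number the simple roots with $\alpha_1=\alpha$ and with each $\{\alpha_1,\cdots,\alpha_i\}$ connected. The roots in the span of $\alpha_1,\cdots,\alpha_i$ form an irreducible root system. Let $\beta_i$ be its highest root. Then (1) holds, and $\mathfrak g_{-\beta_i}\subset\mathfrak n$. For $i\leq j$, the sum $\beta_i+\beta_j$ lies in the span of $\alpha_1,\cdots,\alpha_j$ and is higher than $\beta_j$, so it is not a root. Hence nonzero vectors $E_i\in\mathfrak g_{-\beta_i}$ commute, and we take $u(t)=\exp(\sum t_iE_i)$.
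\end{proof}

\subsection{A Borsuk-Ulam lemma} Let $J=[-1,1]$, with vertices $-1,0,1$ and edges $[-1,0]$, $[0,1]$. The group $\Z/2$ acts on the cellular chain complex $C_*(J^r)$ through $x\mapsto -x$. It acts on the singular chain complex $S_*(M\times M)$ by exchanging the factors. We denote the diagonal of $M\times M$ by $\Delta$. The proof below uses the equivariant class of the diagonal, as in \cite{Ha}.

\begin{lem}\label{BU}
Let $M$ be a topological manifold of dimension $n<r$. There is no equivariant chain map $\Phi:C_*(J^r)\rightarrow S_*(M\times M)$ which sends the vertex $0$ to a single point of $\Delta$ and sends every cell of $\partial J^r$ to a chain in the complement of $\Delta$.
\end{lem}
\begin{proof}
After attaching an open collar, we may assume that $M$ has no boundary. For a chain complex $C$ with an involution, let $H^*_{\Z/2}(C)$ be the cohomology of ${\rm Hom}_{\Z/2}(E\otimes C,\F)$, where $E$ is a free resolution of $\F$ over $\F[\Z/2]$. For the singular complex of a pair of spaces, this is the Borel equivariant cohomology. In degree $n$ it can be computed from the Borel construction with a sphere $S^k$, $k>n+1$.

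The manifold $(M\times M\times S^k)/(\Z/2)$ contains $\Delta\times\R P^k$ as a closed submanifold of codimension $n$. Poincar\'e duality gives its Thom class
\[U\in H^n_{\Z/2}(M\times M,\,M\times M\setminus\Delta).\]
In a chart of $M$, the normal space of the diagonal is $\R^n$, on which the exchange acts by $-1$. So the restriction of $U$ to $\{p\}\times\R P^k$, for $p\in\Delta$, is the top Stiefel-Whitney class of the sum of $n$ tautological line bundles. This class is nonzero.

If $\Phi$ exists, then $\Phi^*U\in H^n_{\Z/2}(C_*(J^r,\partial J^r))$ restricts to a nonzero class on the vertex $0$. But this group vanishes, because $C_*(J^r,\partial J^r)$ has no homology in degrees less than $r$.
\end{proof}

\section{A counting principle for grids in a manifold}

This section involves no group. We consider points of a manifold which are indexed by part of a grid and move with $r$ parameters, and we bound their number.

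\medskip

Fix an integer $T\geq 1$. We triangulate the cube $[0,T]^r$ in the standard way: the simplices are the chains $a^0<\cdots<a^p$ of integer points, for the coordinatewise order, with $a^p-a^0\in\{0,1\}^r$. Two vertices are {\it adjacent} if they lie in a common simplex.

Let $W$ be a set with $m$ elements. Let $\ell(x,x')=\ell(x',x)\in\{0,\cdots,T\}$ be given for all distinct $x,x'\in W$. An {\it $i$-line} is a subset of $W^r$ obtained by fixing all coordinates except the $i$-th. We say that $w,w'\in W^r$ {\it split} at a vertex $a$ of the cube if
\begin{itemize}
\item[(S1)] $a_i=0$ whenever $w_i=w_i'$, and $a_i\leq\ell(w_i,w_i')$ whenever $w_i\neq w_i'$;
\item[(S2)] there is some $j$ with $w_j\neq w_j'$ and $a_j=\ell(w_j,w_j')$.
\end{itemize}

\begin{prop}\label{count}
Let $M$ be a topological manifold with $\dim M<r$, let $Y\subset W^r$, and let $F_w:[0,T]^r\rightarrow M$ be a continuous map for each $w\in Y$. Suppose that
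\begin{itemize}
\item[(1)] for each $i$, each $i$-line $L$, and each simplex $\sigma$ in the facet $\{a_i=0\}$, there are at most $R$ distinct maps among the $F_w|\sigma$ with $w\in L\cap Y$;
\item[(2)] if $w,w'\in Y$ split at a vertex of a simplex $\sigma$, then $F_w(\sigma)\cap F_{w'}(\sigma)=\emptyset$.
\end{itemize}
Then $|Y|\leq c_rT^rRm^{r-1}$, where $c_r$ depends only on $r$.
\end{prop}
\begin{proof}
Consider the following linear equations for a function $z:Y\rightarrow\F$:
\begin{equation}\label{even}
\sum_{w\in L\cap Y,\ F_w|\sigma=f}z(w)=0,
\end{equation}
where $i,L,\sigma$ are as in (1) and $f$ is one of the maps occurring there. There are at most $c_rT^rRm^{r-1}$ equations, so it is enough to show that $z=0$ is the only solution. Suppose instead that $z$ is a solution with $z(v)=1$ for some $v\in Y$. We will build a chain map forbidden by Lemma \ref{BU}.

\medskip

Let $p_i:W\rightarrow\F$ be the indicator function of $\{v_i\}$. For a cell $c$ of $J$ and $x,x'\in W$, we define a chain $\phi_i(c;x,x')$ of the segment $[0,T]$, of the same dimension as $c$. Writing $p=p_i(x)$, $p'=p_i(x')$ and $\ell=\ell(x,x')$, set
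\begin{align*}
\phi_i(0;x,x')&=pp'\,\{0\},\\
\phi_i(1;x,x')&=p(1+p')\,\{\ell\}, & \phi_i([0,1];x,x')&=p(1+p')\,[0,\ell],\\
\phi_i(-1;x,x')&=(1+p)p'\,\{\ell\}, & \phi_i([-1,0];x,x')&=(1+p)p'\,[0,\ell].
\end{align*}
Here $[0,\ell]$ is the sum of its $\ell$ unit edges. When $x=x'$, the last four coefficients vanish and these chains are zero. We have $\phi_i(-c;x,x')=\phi_i(c;x',x)$, and
\begin{equation}\label{error}
\begin{split}
\partial\phi_i([0,1];x,x')&=\phi_i(1;x,x')+\phi_i(0;x,x')+p_i(x)\{0\},\\
\partial\phi_i([-1,0];x,x')&=\phi_i(-1;x,x')+\phi_i(0;x,x')+p_i(x')\{0\}.
\end{split}
\end{equation}
A product of $r$ chains of $[0,T]$ is regarded as a simplicial chain of the cube, by replacing each product cell with the sum of its top-dimensional simplices. Define
\[\Phi(c_1\times\cdots\times c_r)=\sum_{w,w'\in Y}z(w)z(w')\,(F_w,F_{w'})_\#\Big(\prod_{i=1}^r\phi_i(c_i;w_i,w_i')\Big)\in S_*(M\times M).\]
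Exchanging $w$ and $w'$ shows that $\Phi$ is equivariant. The vertex $0$ is sent to the single point $(F_v(0),F_v(0))$, since only $w=w'=v$ contributes.

\medskip

{\bf Claim 1.} $\Phi$ is a chain map.

\medskip

{\it Proof of Claim 1.} By the Leibniz rule and (\ref{error}), the difference between $\partial\Phi$ and $\Phi\partial$ on a cell is a sum of terms, one for each $i$ such that $c_i$ is an edge. If $c_i=[0,1]$, this term is the sum defining $\Phi$ with the $i$-th factor replaced by $p_i(w_i)\{0\}$. The product chain then lies in the facet $\{a_i=0\}$ and does not depend on $w_i'$. Fix $w$, the $i$-line $L$ containing $w'$, and a simplex $\sigma$ of this chain. Their contribution is
\[z(w)\sum_{w'\in L\cap Y}z(w')\,(F_w|\sigma,F_{w'}|\sigma),\]
which is zero by (\ref{even}). The case $c_i=[-1,0]$ is symmetric.

\medskip

{\bf Claim 2.} $\Phi$ sends every cell of $\partial J^r$ to a chain in the complement of $\Delta$.

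\medskip

{\it Proof of Claim 2.} Such a cell has $c_j=\pm1$ for some $j$. Let $a$ be a vertex of a simplex $\sigma$ occurring in the product chain for a pair $w,w'$. If $c_i=0$, then $w_i=w_i'$ and $a_i=0$. If $c_i\neq0$, then exactly one of $w_i,w_i'$ equals $v_i$, and $a_i\leq\ell(w_i,w_i')$, with equality for $i=j$. So $w$ and $w'$ split at $a$, and (2) applies.

\medskip

The two claims contradict Lemma \ref{BU}.
\end{proof}

In the applications, $F_w$ comes from a single point $y_w$, which is observed at each vertex $a$ through a different homeomorphism and is rounded off there. The next lemma interpolates between the rounded points.

\begin{lem}\label{interp}
Let $Z$ be a metric space. For each $w\in Y$ and each vertex $a$ of the cube, let $y_w\in Z$ and let $g_{w,a}$ be a homeomorphism of $Z$. Let $\rho_0,\cdots,\rho_{4r}$ be positive numbers such that, for each $j<4r$, we have $\rho_{j+1}\geq3\rho_j$ and
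\begin{itemize}
\item[(i)] every ball $B(x,\rho_j)$ is contractible in $B(x,\rho_{j+1})$;
\item[(ii)] for adjacent $a,a'$, the map $g_{w,a'}g_{w,a}^{-1}$ sends points at distance less than $\rho_j$ to points at distance less than $\rho_{j+1}$.
\end{itemize}
Let $\Pi:Z\rightarrow Z$ be any map that moves each point by less than $\rho_0$, and call the pair $(g_{w,a},\Pi(g_{w,a}y_w))$ the label of $w$ at $a$. Then there are continuous maps $F_w:[0,T]^r\rightarrow Z$ such that, for every simplex $\sigma$,
\begin{itemize}
\item[(a)] $F_w|\sigma=F_{w'}|\sigma$ if $w$ and $w'$ have the same label at each vertex of $\sigma$;
\item[(b)] $g_{w,a}F_w(\sigma)\subset B(g_{w,a}y_w,\rho_{4r})$ for each vertex $a$ of $\sigma$.
\end{itemize}
\end{lem}
\begin{proof}
We define the maps on the simplices of dimension $p$ by induction, with $\rho_{4p}$ in place of $\rho_{4r}$. For a vertex, set $F_w(a)=g_{w,a}^{-1}\Pi(g_{w,a}y_w)$.

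Let $\dim\sigma=p\geq1$ and fix a vertex $a$ of $\sigma$. Divide $Y$ into classes according to the labels on $\sigma$. The maps already defined on $\partial\sigma$ agree within each class. Choose one $w$ in a class. By induction and (ii), $g_{w,a}F_w(\partial\sigma)\subset B(g_{w,a}y_w,\rho_{4p-3})$. By (i), $F_w$ extends over $\sigma$ with $g_{w,a}F_w(\sigma)\subset B(g_{w,a}y_w,\rho_{4p-2})$. We use this extension for every $w'$ in the class. Since $g_{w',a}=g_{w,a}$, and $g_{w',a}y_{w'}$ is within $2\rho_0$ of $g_{w,a}y_w$, the inclusion (b) holds for $w'$ at $a$ with radius $\rho_{4p-1}$. By (ii), it holds at the other vertices with radius $\rho_{4p}$.
\end{proof}

\section{Invariant measures for Lipschitz actions}

We now prove the following theorem, from which the first main theorem follows at once.

\begin{thm}\label{stiff}
Let $\Gamma$ be a higher rank lattice of rank $r$, with a Furstenberg measure $\mu$. Let $X$ be a moderate compact metric space which embeds topologically in a manifold of dimension less than $r$. Then, for every Lipschitz action of $\Gamma$ on $X$, all $\mu$-stationary measures are $\Gamma$-invariant.
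\end{thm}

Suppose that this fails. By the Krein-Milman theorem, some ergodic stationary measure $\nu$ is not invariant. Let $\pi:X\rightarrow G/Q$ be given by Theorem \ref{NZ}. After enlarging $Q$ we may assume that it is maximal, and we take $u$ and $\beta_i$ from Lemma \ref{u}.

\medskip

Let $\mathcal D\subset G$ be a Borel fundamental domain for the left action of $\Gamma$, with its normalized Haar measure. On $\Omega=\mathcal D\times[0,1)^r\times X$, consider the probability measure
\[d\PP(g,t,y)=d\nu_{gu(t)P}(y)\,dt\,dg.\]
By (\ref{dirac}),
\begin{equation}\label{read}
\pi(y)=gu(t)Q\quad\text{for $\PP$-almost every }(g,t,y).
\end{equation}

For $a\in\Z_{\geq0}^r$, let $h_a=\exp H$, where $\beta_i(H)=a_i\log2$ for all $i$. Let $\lfloor t\rfloor_a$ be obtained from $t$ by keeping the first $a_i$ binary digits of each $t_i$. Let $t'\in[0,1)^r$ be formed by the remaining digits, that is, $t_i'=2^{a_i}t_i \bmod 1$. By Lemma \ref{u},
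\[u(t)h_a=u(\lfloor t\rfloor_a)\,h_a\,u(t').\]
For $\omega=(g,t,y)$, write
\[gu(\lfloor t\rfloor_a)h_a=\gamma_a(\omega)\,g'\quad\text{with }\gamma_a(\omega)\in\Gamma,\ g'\in\mathcal D,\]
and put $S_a\omega=(g',t',\gamma_a(\omega)^{-1}y)$. Note that $\gamma_a(\omega)$ and $g'$ depend only on $g$ and $\lfloor t\rfloor_a$. From the definitions,
\begin{equation}\label{cocycle}
S_{a+b}=S_bS_a,\qquad\gamma_{a+b}(\omega)=\gamma_a(\omega)\gamma_b(S_a\omega).
\end{equation}

Each $S_a$ preserves $\PP$. Indeed, given $\lfloor t\rfloor_a$, the variables $g'$ and $t'$ are independent and uniformly distributed, because right translations preserve the measure on $\Gamma\backslash G$. Given these as well, $\gamma_a(\omega)^{-1}y$ has law $\nu_{g'u(t')P}$, by equivariance and since $h_a\in P$.

\medskip

By (\ref{read}), the pair $(g,y)$ determines $t$. The next proposition is a quantitative form of this fact: knowing $y$ to a precision exponential in $k$ leaves few candidates for the first $k$ digits of $t$. We write $\one=(1,\cdots,1)$.

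\begin{prop}\label{decode}
There is a constant $\kappa\geq1$ with the following property. For every $\epsilon>0$ and all sufficiently large $k$, setting $q=2^k$, there is a Borel set $\Omega_k\subset\Omega$ with $\PP(\Omega_k)>1-\epsilon$ such that
\begin{itemize}
\item[(1)] if $a\in\{0,\cdots,k\}^r$ and $\omega,S_a\omega\in\Omega_k$, then $\gamma_a(\omega)$ and its inverse are $q^\kappa$-Lipschitz on $X$;
\item[(2)] for every $g\in\mathcal D$ and every ball $B\subset X$ of radius $q^{-\kappa-1}$,
\[\big|\{\lfloor t\rfloor_{k\one}:(g,t,y)\in\Omega_k\text{ for some }y\in B\}\big|\leq q^\epsilon.\]
\end{itemize}
\end{prop}
\begin{proof}
Choose $\theta\in(0,1/2)$ with $H(\theta)+r\theta\leq\epsilon$, where $H$ is the binary entropy function. Choose $\eta>0$ with $\eta+\eta/\theta<\epsilon$. By inner regularity, there is a compact set $K\subset\Omega$ with $\PP(K)>1-\eta$, on which (\ref{read}) holds and no $t_i$ equals $1/2$.

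The value of $\lfloor t\rfloor_{\one}$ divides $K$ into finitely many compact pieces. Their projections to $\mathcal D\times X$ are disjoint, since $t\mapsto u(t)Q$ is injective. So there is $\delta>0$ such that
\begin{equation}\label{lusin}
(g,t,y),(g,\tilde t,\tilde y)\in K\text{ and }d(y,\tilde y)<\delta\ \Longrightarrow\ \lfloor t\rfloor_{\one}=\lfloor\tilde t\rfloor_{\one}.
\end{equation}
For $\omega\in\Omega$, let $E(\omega)$ be the set of $j\in\{0,\cdots,k-1\}$ with $S_{j\one}\omega\notin K$, and let
\[\Omega_k=\{\omega\in K:|E(\omega)|\leq\theta k\}.\]
The mean of $|E(\omega)|$ is less than $\eta k$, so $\PP(\Omega_k)>1-\epsilon$ by Markov's inequality.

\medskip

If $a\in\{0,\cdots,k\}^r$ and $\omega,S_a\omega\in K$, then $\gamma_a(\omega)=gu(\lfloor t\rfloor_a)h_a(g')^{-1}$ satisfies $d_G(e,\gamma_a(\omega))\leq c_1k+c_2$. Here $c_1$ comes from $h_a$, and only $c_2$ depends on $K$. By Theorem \ref{LMR}, $\gamma_a(\omega)^{\pm1}$ is then $q^\kappa$-Lipschitz for all large $k$. The constant $\kappa$ depends on $c_1$, on $\Gamma$, and on the Lipschitz constants of its generators, but not on $K$ or $\epsilon$. This proves (1), with $K$ in place of $\Omega_k$.

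\medskip

For (2), take $k$ so large that $2/q<\delta$. Let $\omega=(g,t,y)$ and $\tilde\omega=(g,\tilde t,\tilde y)$ lie in $\Omega_k$, with $y,\tilde y\in B$ and $E(\omega)=E(\tilde\omega)$. Suppose that $\lfloor t\rfloor_{j\one}=\lfloor\tilde t\rfloor_{j\one}$ for some $j<k$ outside $E(\omega)$. Then $\gamma_{j\one}(\omega)=\gamma_{j\one}(\tilde\omega)$. The points $S_{j\one}\omega$ and $S_{j\one}\tilde\omega$ lie in $K$ and have the same first coordinate. Their last coordinates are at distance at most $2q^{-\kappa-1}q^{\kappa}<\delta$. By (\ref{lusin}), $t$ and $\tilde t$ have the same digits in position $j+1$.

So $\lfloor t\rfloor_{k\one}$ is determined by the set $E(\omega)$ and by the digits of $t$ in the positions $j+1$ with $j\in E(\omega)$. The number of possibilities is at most
\[\sum_{l\leq\theta k}\binom kl2^{rl}\leq2^{(H(\theta)+r\theta)k}\leq q^\epsilon.\qedhere\]
\end{proof}

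\begin{proof}[Proof of Theorem \ref{stiff}]
We keep the notation above and derive a contradiction. Let $s$ be the exponent in (M1), and put $\kappa'=s((4r+1)\kappa+2)$. Fix an integer $D\geq r\kappa'+1$, and let $T=D-1$. Apply Proposition \ref{decode} with $\epsilon=1/(2D^r)$. These constants stay fixed while $k$, and so $q=2^k$, tends to infinity.

Let $W$ be the set of words of length $D$ in the letters $0,\cdots,q-1$, so that $m=q^D$. Let $\ell(x,x')\in\{0,\cdots,T\}$ be the length of the longest common prefix of distinct words $x,x'$. The {\it address} of $t\in[0,1)^r$ is the element $w\in W^r$ for which $w_i$ consists of the first $D$ digits of $t_i$ in base $q$. For a vertex $a$ of $[0,T]^r$, write $w\sim_aw'$ if $w_i$ and $w_i'$ have the same first $a_i$ letters for every $i$. Let $n_a(w)$ be the vector whose $i$-th entry is the letter of $w_i$ in position $a_i+1$.

\medskip

The cube has $D^r$ vertices. So, with probability at least $1/2$, we have $S_{ka}\omega\in\Omega_k$ for every vertex $a$. By Fubini's theorem, we can fix $g\in\mathcal D$ and a set $Y'\subset W^r$ with $|Y'|\geq m^r/2$ as follows: for each $w\in Y'$ there is $\omega_w=(g,t_w,y_w)$, with $t_w$ of address $w$, such that
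\[S_{ka}\omega_w\in\Omega_k\quad\text{for every vertex }a.\]
Put $g_{w,a}=\gamma_{ka}(\omega_w)^{-1}$. If $w\sim_aw'$, then $g_{w,a}=g_{w',a}$, and $S_{ka}\omega_w$ and $S_{ka}\omega_{w'}$ have the same first coordinate.

\medskip

{\bf Claim 1.} There is a set $Y\subset Y'$ with $|Y|\geq q^{-1/2}m^r/2$ such that
\[d(g_{w,a}y_w,g_{w,a}y_{w'})\geq q^{-\kappa-1}\]
for every vertex $a$ and all $w,w'\in Y$ with $w\sim_aw'$ and $n_a(w)\neq n_a(w')$.

\medskip

{\it Proof of Claim 1.} For $w\in Y'$ and a vertex $a$, consider the set
\[\mathcal L(w,a)=\{n_a(w'):w'\in Y',\ w'\sim_aw,\ d(g_{w,a}y_w,g_{w,a}y_{w'})<q^{-\kappa-1}\}.\]
It contains $n_a(w)$. By Proposition \ref{decode}(2), applied to the points $S_{ka}\omega_{w'}$, it has at most $q^\epsilon$ elements. Choose a uniformly random linear order on $\{0,\cdots,q-1\}^r$ for each vertex $a$, independently. Let $Y$ consist of those $w\in Y'$ for which, at every $a$, the least element of $\mathcal L(w,a)$ is $n_a(w)$.

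Each $w\in Y'$ lies in $Y$ with probability at least $q^{-\epsilon D^r}=q^{-1/2}$. So $Y$ has the required size for some choice of the orders. If $w,w'\in Y$ violated the inequality at $a$, then $n_a(w)$ and $n_a(w')$ would both belong to $\mathcal L(w,a)$ and to $\mathcal L(w',a)$. Each would precede the other, which is impossible.

\medskip

{\bf Claim 2.} For large $k$, we have $|Y|\leq c_rT^rq^{r\kappa'}m^{r-1}$.

\medskip

{\it Proof of Claim 2.} We apply Lemma \ref{interp} to $X$, with
\[\rho_j=q^{-(4r+1-j)\kappa-2},\qquad j=0,\cdots,4r.\]
Since $\rho_{j+1}=q^\kappa\rho_j$, condition (i) follows from (M2) when $k$ is large. For adjacent vertices $a<a'$, the identity (\ref{cocycle}) gives
\[g_{w,a}g_{w,a'}^{-1}=\gamma_{k(a'-a)}(S_{ka}\omega_w).\]
This map and its inverse are $q^\kappa$-Lipschitz by Proposition \ref{decode}(1), so (ii) holds. By (M1), we can choose $\Pi$ with at most $\rho_0^{-s}=q^{\kappa'}$ values. We obtain maps $F_w$ into $X$, and hence into a manifold of dimension less than $r$. It remains to check the hypotheses of Proposition \ref{count}.

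A simplex $\sigma$ in the facet $\{a_i=0\}$ has at most $r$ vertices. At each of them, $g_{w,a}$ is constant as $w$ runs through the points of $Y$ on an $i$-line. By (a), hypothesis (1) holds with $R=q^{r\kappa'}$.

Suppose that $w,w'\in Y$ split at a vertex $a$ of $\sigma$. Then $w\sim_aw'$ by (S1), and $n_a(w)\neq n_a(w')$ by (S2). By Claim 1, the points $g_{w,a}y_w$ and $g_{w,a}y_{w'}$ are at distance at least $q^{-\kappa-1}\geq2\rho_{4r}$. By (b), $F_w(\sigma)$ and $F_{w'}(\sigma)$ are disjoint. This is hypothesis (2).

\medskip

Together, the claims give $q^{D-1/2}\leq2c_rT^rq^{r\kappa'}$. Since $D\geq r\kappa'+1$, this is false for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The manifold $M$ is moderate. Every nonempty closed invariant subset carries a $\mu$-stationary measure, and this measure is invariant by Theorem \ref{stiff}, applied to $M$.
\end{proof}

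\section{Projective factors of actions on absolute neighborhood retracts}

When the factor map is continuous and defined on the whole space, the preimages of open sets in $G/Q$ can be used in place of small balls. The metric assumptions then disappear, and the equations (\ref{even}) are replaced by equations in homology.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\pi:X\rightarrow G/Q$ be continuous and equivariant. We may assume that $Q$ is maximal and contains $P$, and we use the notation of Section \ref{roots}. The map $\pi$ is onto, because $\Gamma$ acts minimally on $G/Q$ (\cite[Lemma 8.5]{Mo}).

Give $\mathfrak n$ a Euclidean norm for which the root spaces are orthogonal. Choose successively open sets $O_r,O_{r-1},\cdots,O_0$ in $\exp\mathfrak n$, each the exponential of a ball centered at $0$, such that
\[C_p:=u([0,1]^r)\,\overline{O_{p+1}}\subset O_p\quad\text{for }p=0,\cdots,r-1.\]
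Choose $c>0$ such that $u(t)\notin\overline{O_1}\,\overline{O_1}^{\,-1}$ whenever $\max|t_i|\geq c$. Choose a compact set $G_0\subset G$ whose image in $\Gamma\backslash G$ has normalized measure greater than $1-2^{-r-1}$.

\medskip

Let $m$ be a large integer. Take $H_j\in\mathfrak a$ with $\alpha_j(H_j)>0$ and $\alpha_i(H_j)=0$ for $i\neq j$. By Lemma \ref{u}(1), $\beta_i(H_j)$ is positive for $j\leq i$ and zero for $j>i$. So we can scale $H_1,\cdots,H_r$ in turn to get
\[\beta_i(H_i)\geq\log(cm)+\sum_{j\neq i}\beta_i(H_j)\quad\text{for every }i.\]
Write $[r]=\{1,\cdots,r\}$. For $I\subset[r]$ and $w\in\{1,\cdots,m\}^r$, set
\[h(I,w)=u(t)\exp\Big(\sum_{i\in I}H_i\Big),\]
where $t_i=cw_ie^{-\beta_i(H_i)}$ for $i\in I$ and $t_i=0$ otherwise. For $i\notin I$, the choice of the $H_j$ gives
\begin{equation}\label{step}
h(I\cup\{i\},w)\in h(I,w)\,u([0,1]^r)\exp(H_i).
\end{equation}
By averaging over $\Gamma\backslash G$, there is $g\in G$ such that the set
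\[Y=\{w:gh(I,w)\in\Gamma G_0\text{ for all }I\subset[r]\}\]
has at least $m^r/2$ elements. Let $Y_I$ be the set of restrictions $w|I$ with $w\in Y$. Since $h(I,w)$ depends only on $I$ and $v=w|I$, we may define, for $v\in Y_I$,
\[U(I,v)=\pi^{-1}\big(gh(I,w)O_{|I|}Q\big),\qquad K(I,v)=\pi^{-1}\big(gh(I,w)C_{|I|}Q\big),\]
the latter for $I\neq[r]$. Conjugation by $\exp(H_i)$ maps each $O_p$ into itself. So (\ref{step}) yields
\[U(I\cup\{i\},v')\subset K(I,v)\subset U(I,v)\quad\text{whenever }i\notin I\text{ and }v'|I=v.\]

{\bf Claim 1.} The maps $H_p(K(I,v))\rightarrow H_p(U(I,v))$, for $p<r$, have rank at most a constant $b$ that does not depend on $m$.

\medskip

{\it Proof of Claim 1.} An open subset $U$ of $X$ is an ANR, so it has the homotopy type of a CW complex. Hence the homology of a compact subset of $U$ has finite-dimensional image in that of $U$. For $g_0\in G_0$ and $j<r$, there are a compact set $K'$ and an open set $U'$ in $G/Q$ with
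\[g_1C_jQ\subset K'\subset U'\subset g_1O_jQ\]
for all $g_1$ near $g_0$. Finitely many such neighborhoods cover $G_0$. After a translation by an element of $\Gamma$, each inclusion in the claim therefore factors through one of finitely many inclusions $\pi^{-1}(K')\subset\pi^{-1}(U')$.

\medskip

For each $w\in Y$, choose a point $y_w\in U([r],w)$.

\medskip

{\bf Claim 2.} For large $m$, there are a nonzero function $z:Y\rightarrow\F$ and singular chains $\xi(I,v)$ of dimension $r-|I|$ in $U(I,v)$, such that $\xi([r],w)=z(w)y_w$ and, for $I\neq[r]$,
\begin{equation}\label{fill}
\partial\xi(I,v)=\sum_{i\notin I}\ \sum_{v'\in Y_{I\cup\{i\}},\ v'|I=v}\xi(I\cup\{i\},v').
\end{equation}

{\it Proof of Claim 2.} We construct the chains as linear functions of $z$, by downward induction on $|I|$, restricting $z$ to a smaller subspace at each step. The right side of (\ref{fill}) is a chain in $K(I,v)$. It is a cycle, since each term of its boundary occurs twice. By Claim 1, it bounds in $U(I,v)$ for all $z$ in a subspace of codimension at most $b$. On that subspace we choose $\xi(I,v)$ linearly in $z$. The total codimension is at most $2^rbm^{r-1}$, which is less than $|Y|$ for large $m$.

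\medskip

Fix $w\in Y$ with $z(w)=1$. For each $i$, the sets $U(\{i\},v)$ have pairwise disjoint closures, by the choice of $c$. Take a continuous function $f_i:X\rightarrow[0,1]$ which equals $1$ on $U(\{i\},w_i)$ and $0$ on the others. Let $f=(f_1,\cdots,f_r)$, and let $A_I$ be the face of $[0,1]^r$ on which $x_i=1$ for all $i\in I$.

The chain $f_\#\xi(I,w|I)$ lies in $A_I$, and its boundary lies in $\partial A_I$. We show by downward induction that it is nonzero in $H_{r-|I|}(A_I,\partial A_I)$. For $I=[r]$, this says that $z(w)=1$. Otherwise, pick $i\notin I$. Under $f$, all terms on the right side of (\ref{fill}) except $\xi(I\cup\{i\},w|I\cup\{i\})$ go into facets of $A_I$ other than $A_{I\cup\{i\}}$. So the boundary map, followed by excision of those facets, takes the class for $I$ to the class for $I\cup\{i\}$, which is nonzero.

Put $X_0=f^{-1}(\partial[0,1]^r)$. The case $I=\emptyset$ shows that $f$ is nonzero on $H_r(X,X_0)$. If $\dim X<r$, then $f|X_0$ extends to a map from $X$ into the sphere $\partial[0,1]^r$ (\cite[Theorem VI.4]{HW}). This extension is linearly homotopic to $f$ relative to $X_0$, so $f$ vanishes on $H_r(X,X_0)$. Hence $\dim X\geq r$.
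\end{proof}

\section{Homological finiteness for finite index subgroups of $SL_n(\mathbb Z)$}

In this section $r=n-1\geq2$. An infinite action on the first homology gives a map to a torus, and we find the grid there. We use the following theorem of Berend (\cite{Be}).

\begin{thm}\label{Berend}
Let $\Lambda$ be an abelian group of automorphisms of the torus $\mathbb T^N$. Suppose that
\begin{itemize}
\item[(1)] some element of $\Lambda$ and all its positive powers have irreducible characteristic polynomials over $\mathbb Q$;
\item[(2)] each common eigenvector has an eigenvalue of modulus greater than $1$ for some element of $\Lambda$;
\item[(3)] $\Lambda$ contains a subgroup isomorphic to $\Z^2$.
\end{itemize}
Then $\mathbb T^N$ is the only infinite closed $\Lambda$-invariant subset of $\mathbb T^N$.
\end{thm}

\begin{lem}\label{cartan}
Let a finite index subgroup $\Gamma$ of $SL_n(\Z)$ act by automorphisms, with infinite image, on a finitely generated free abelian group $V$. Then there are a subgroup $\Lambda\cong\Z^r$ of $\Gamma$ and a $\Lambda$-equivariant quotient $\Z^N$ of $V$ such that
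\begin{itemize}
\item[(1)] $\R^N$ has a basis $e_1,\cdots,e_N$ with $\lambda e_i=e^{\chi_i(\lambda)}e_i$, where the homomorphisms $\chi_i:\Lambda\rightarrow\R$ are nonzero and distinct;
\item[(2)] $(\chi_1,\cdots,\chi_r)$ embeds $\Lambda$ as a lattice in $\R^r$;
\item[(3)] $\mathbb T^N$ is the only infinite closed $\Lambda$-invariant subset of $\mathbb T^N$.
\end{itemize}
\end{lem}
\begin{proof}
By superrigidity (\cite[\S16]{BMS}), the action agrees on a finite index subgroup $\Gamma'$ with a nontrivial algebraic representation of $SL_n$. Take a totally real number field of degree $n$ whose Galois closure has Galois group ${\rm Sym}(n)$. Its totally positive units act on its ring of integers and so form a subgroup of $SL_n(\Z)$. Let $\Lambda$ be the intersection of this subgroup with $\Gamma'$. By Dirichlet's unit theorem, $\Lambda$ is conjugate over $\R$ to a lattice in the group of positive diagonal matrices of determinant one.

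Thus $\Lambda$ is diagonalizable on $V\otimes\R$, with positive characters given by the weights of the representation. Distinct weights give distinct characters, and the Galois group permutes the characters as ${\rm Sym}(n)$ permutes the weights. Choose an irreducible quotient of the $\Lambda$-module $V\otimes\mathbb Q$ in which a nonzero weight occurs, and let $\Z^N$ be the image of $V$. The characters of this quotient form one Galois orbit, each with multiplicity one. So its weights form the ${\rm Sym}(n)$-orbit of a nonzero weight, and such an orbit spans the $r$-dimensional space of weights. This gives (1) and, after renumbering, (2).

If the numbers $\chi_i(\lambda)$ are distinct, then the eigenvalues of each positive power of $\lambda$ are distinct and Galois conjugate. So the first condition of Theorem \ref{Berend} holds. The other two follow from (1) and (2), and we obtain (3).
\end{proof}

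\begin{proof}[Proof of Theorem \ref{main3}]
After passing to a finite index subgroup, we may assume that $M$ is connected. Suppose that the action on $H_1(M;\Z)$ is infinite. Then so is the action on its torsion-free quotient $V$. Take $\Lambda$ and $\Z^N$ from Lemma \ref{cartan}, and let $p:Z\rightarrow M$ be the connected covering with deck group $\Z^N$. Each $\lambda\in\Lambda$ has lifts $\tilde\lambda$ to $Z$, and these satisfy $\tilde\lambda(v+x)=\lambda v+\tilde\lambda x$ for $v\in\Z^N$.

\medskip

{\bf Claim.} There is a continuous surjection $\psi:Z\rightarrow\R^N$ with $\psi(v+x)=v+\psi(x)$ for $v\in\Z^N$, such that $\psi\tilde\lambda-\lambda\psi$ is constant for every lift $\tilde\lambda$ of every $\lambda\in\Lambda$.

\medskip

{\it Proof of the Claim.} Choose $\tau\in\Lambda$ with $\chi_i(\tau)\neq0$ for all $i$, and a lift $\tilde\tau$. The operator $\mathcal A\varphi=\varphi\tilde\tau-\tau\varphi$ is invertible on the Banach space of continuous deck-invariant maps $\varphi:Z\rightarrow\R^N$. Indeed, in each coordinate it is an invertible isometry minus a scalar of modulus different from $1$. A partition of unity gives a continuous map $\psi_0:Z\rightarrow\R^N$ with $\psi_0(v+x)=v+\psi_0(x)$. The map $\psi_0\tilde\tau-\tau\psi_0$ is deck-invariant. So we can correct $\psi_0$ by a deck-invariant map to obtain $\psi$ with $\psi\tilde\tau=\tau\psi$.

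For $\lambda\in\Lambda$, we have $\tilde\lambda\tilde\tau=v+\tilde\tau\tilde\lambda$ for some $v\in\Z^N$. Hence the deck-invariant map $\varphi=\psi\tilde\lambda-\lambda\psi$ satisfies $\mathcal A\varphi=v$, and so it is the constant $(1-\tau)^{-1}v$. It follows that $\det(1-\tau)\,\psi$ induces a $\Lambda$-equivariant map $M\rightarrow\mathbb T^N$. Its image is connected, and it is not a point since $\psi$ is not constant. By Lemma \ref{cartan}(3), this map is onto. Consequently, the map $M\rightarrow\mathbb T^N$ induced by $\psi$ has an image of positive Haar measure. This image is closed and invariant under the ergodic automorphism $\tau$, so it is the whole torus. Thus $\psi$ is onto.

\medskip

Make $e_1,\cdots,e_N$ orthonormal, choose a metric $d_M$ on $M$, and set
\[d(x,x')=d_M(px,px')+|\psi(x)-\psi(x')|.\]
The map $(p,\psi):Z\rightarrow M\times\R^N$ is injective and proper, so $d$ is a metric inducing the topology of $Z$. The deck group acts isometrically and cocompactly. Hence $Z$ is uniformly locally contractible, and the lifts of any one element of $\Lambda$ have a common modulus of uniform continuity.

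Let $T$ be a large integer and $m=\lfloor e^T\rfloor$. Take $W=\{1,\cdots,m\}$ and $Y=W^r$, and let $\ell$ be the constant $T$. For $w\in Y$, choose $y_w\in Z$ with $\psi(y_w)=\sum_{i\leq r}w_ie_i$. By Lemma \ref{cartan}(2), there is $c>0$, independent of $T$, such that for each vertex $a$ of $[0,T]^r$ we can choose $\lambda_a\in\Lambda$ with
\[|\chi_i(\lambda_a)-(a_i-T)|\leq c\quad\text{for }i=1,\cdots,r.\]
Let $g_a$ be a lift of $\lambda_a$. By the Claim,
\begin{equation}\label{linear}
\psi(g_ay_w)-\psi(g_ay_{w'})=\sum_{i\leq r}e^{\chi_i(\lambda_a)}(w_i-w_i')e_i.
\end{equation}

For adjacent $a,a'$, the elements $\lambda_{a'}\lambda_a^{-1}$ lie in a finite set independent of $T$. So, starting from $\rho_{4r}=e^{-c}/2$, we can choose $\rho_{4r-1},\cdots,\rho_0$ independently of $T$ to satisfy the hypotheses of Lemma \ref{interp} with $g_{w,a}=g_a$. Let $\Pi$ take its values in a maximal subset of $Z$ whose points are at mutual distance at least $\rho_0$. We obtain maps $F_w:[0,T]^r\rightarrow Z$.

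If $a_i=0$ and $w$ runs through an $i$-line, then the points $\psi(g_ay_w)$ form a set of diameter at most $e^c$, by (\ref{linear}). Since $M$ is compact, $\Pi(g_ay_w)$ takes a bounded number of values on this line. So hypothesis (1) of Proposition \ref{count} holds with $R$ independent of $T$. If $w$ and $w'$ split at $a$, then $w_j\neq w_j'$ and $a_j=T$ for some $j$. By (\ref{linear}), $d(g_ay_w,g_ay_{w'})\geq e^{-c}=2\rho_{4r}$, so hypothesis (2) holds too.

Since $\dim Z<r$, we conclude that $\lfloor e^T\rfloor\leq c_rT^rR$. This is false for large $T$.
\end{proof}

\section{Examples and questions}\label{examples}

The examples below show how far the hypotheses can be relaxed, and how dendrites fit into Theorem \ref{stiff}.

\begin{exa}\label{proj}
A lattice in $SL_{r+1}(\R)$ acts smoothly on the flag manifold $\R P^r$ and preserves no probability measure there. So the dimension bounds in Theorems \ref{main1} and \ref{main2} are optimal for these lattices. The action of $SL_n(\Z)$ on $\mathbb T^n$ shows that Theorem \ref{main3} fails in dimension $n$. Our argument leaves dimension $n-1$ undecided.
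\end{exa}

On a dendrite, as on the circle, the Lipschitz condition is no restriction.

\begin{exa}
Let a finitely generated group $\Gamma$ act on a nondegenerate dendrite $X$. Take a nonatomic probability measure $m_0$ on $X$ that gives positive mass to every nondegenerate arc. For small $\epsilon>0$, the measure $m_1=\sum_\gamma\epsilon^{|\gamma|}\gamma_*m_0$ is finite. Then $d(x,y)=m_1([x,y])$ is a compatible geodesic metric, for which the generators are $\epsilon^{-1}$-Lipschitz. Its balls are contractible, and a ball of small radius $\rho$ has mass at least $\rho$. So $X$ is moderate. Since dendrites embed in the plane, Theorem \ref{stiff} applies to every continuous action on a dendrite by a lattice of rank at least $3$. In this case the existence of an invariant measure is known from \cite{DM}.
\end{exa}

The next example shows that (M2) cannot be dropped from Theorem \ref{stiff}. Thus Lipschitz constants and covering numbers alone do not force an invariant measure.

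\begin{exa}
Let $\Gamma$ act on $\R P^r$ as in Example \ref{proj}. By the Hahn-Banach theorem, there are finitely many continuous functions $f_i$ and elements $\gamma_i\in\Gamma$ with $\sum_i(f_i-f_i\circ\gamma_i)>1$. The inequality survives if we replace the $f_i$ by close approximations that are constant on the pieces of a finite partition $\mathcal P$ generated by small round balls. Let $X\subset\mathcal P^\Gamma$ be the closure of the set of itineraries of points of $\R P^r$, with the shift action. The inequality passes to $X$, so $X$ carries no invariant probability measure.

Let two points of $X$ be at distance $2^{-L}$ if $L$ is the least word length at which they differ. Then the action is Lipschitz. An itinerary over a finite set $S\subset\Gamma$ is determined by the signs of $O(|S|)$ quadratic forms in $r+1$ variables. So the number of these itineraries is polynomial in $|S|$ (\cite{Wa}), and (M1) holds. Finally, $X$ is totally disconnected, so it embeds in the line.
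\end{exa}

Two steps separate Theorem \ref{main1} from the full picture known on the circle. The first is to remove the Lipschitz condition. By Theorems \ref{NZ} and \ref{main2}, an action without an invariant measure would have a measurable projective factor but no continuous one.

\begin{ques}
Let $\Gamma$ be a higher rank lattice of rank $r$. Does every continuous action of $\Gamma$ on a compact ANR of dimension less than $r$ preserve a probability measure?
\end{ques}

The second is the analogue of the theorem of Deroin-Hurtado.

\begin{ques}
Let $\Gamma$ be a lattice in $SL_{r+1}(\R)$ with $r\geq3$. Is every Lipschitz action of $\Gamma$ on a compact manifold of dimension less than $r$ finite?
\end{ques}

\end{document}
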